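\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\newtheorem{Alemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{setup}[thm]{Set-up}
\newtheorem{definition}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Pro}{\mathrm{Pr}}
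\newcommand{\pH}{{}^{\mathfrak p}\mathcal{H}}

\begin{document}

\title[A converse to the Decomposition Theorem]{Unipotent monodromy and a converse to the Decomposition Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, on curves and surfaces, the unipotent part of the local monodromy of a local system can be removed by geometric operations that can be undone. It follows that a simple perverse sheaf with support of dimension at most two is a direct summand of the direct image of a semisimple local system on a smooth projective variety if and only if it is quasi-unipotent. We determine the least possible dimension of this variety, and we prove a version for Hodge modules.

There are two applications in arbitrary dimension. Simpson's conjecture on integral variations of Hodge structure and the relative Fontaine--Mazur conjecture both reduce to smooth projective curves. The Decomposition Theorem for all quasi-unipotent semisimple perverse sheaves follows, by topological arguments, from Sabbah's theorem for local systems on smooth projective varieties.
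\end{abstract}

\maketitle

\section*{Introduction}

Hodge theory with coefficients comes in two levels of difficulty. On a smooth projective variety, semisimple local systems are governed by the harmonic theory of Corlette and Simpson \cite{Corlette,Simpson92}. On an open variety one must also control their degeneration at infinity. A finite cover removes local monodromy of finite order, but no cover removes unipotent monodromy. The Decomposition Theorem reflects this division. Sabbah \cite{Sabbah} proved it for semisimple local systems on smooth projective varieties, and Wei and Yang \cite{WY} found a short geometric proof of this case. The known proofs for general semisimple perverse sheaves need much more. It is therefore natural to ask how much of the general theory is already contained in the projective one, and in particular which perverse sheaves occur in Sabbah's theorem. We answer this when the support has dimension at most two, and we show that this case has consequences in every dimension.

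All varieties are complex and irreducible, and local systems have finite rank and complex coefficients. An \emph{arc} in a smooth variety $U$ is a holomorphic map from a punctured disc to $U$ which extends to a holomorphic map from the disc to a compactification of $U$. A local system $V$ on $U$ has \emph{depth at most $k$} if its monodromy $T$ along every arc satisfies
\[ (T^m-1)^{k+1}=0\quad\text{for some } m\geq 1. \]
It is \emph{quasi-unipotent} if it has finite depth. These notions do not change when $U$ is shrunk, so they also apply to a simple perverse sheaf $\IC_Z(V)$. Our first result is a converse to both the Decomposition Theorem and the monodromy theorem.

\begin{Lthm}\label{thm:converse}
Let $P$ be a simple perverse sheaf on a projective variety $X$ whose support has dimension $n\leq 2$, and let $k\geq 0$. The following are equivalent.
\begin{enumerate}
\item[(i)] $P$ has depth at most $k$.
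\item[(ii)] There are a smooth projective variety $Y$ with $\dim Y\leq n+k$, a morphism $f\colon Y\to X$ and a semisimple local system $W$ on $Y$ such that a shift of $P$ is a direct summand of $Rf_*W$.
\end{enumerate}
In particular, $P$ occurs in Sabbah's theorem if and only if it is quasi-unipotent.
\end{Lthm}

No rigidity, integrality or Hodge-theoretic hypothesis is made on $P$. By the Lefschetz hyperplane theorem, every smooth quasi-projective variety of dimension at least two contains a smooth surface with the same fundamental group. So, after restriction to such a surface, the theorem applies to every irreducible quasi-unipotent local system in any dimension.

Theorem \ref{thm:converse} is an instance of a general d\'evissage principle. A \emph{generic local system} on a variety is a local system on a smooth dense open subset, taken up to shrinking that subset. It is \emph{unramified} if it extends to a smooth projective model. We call a class of generic local systems \emph{stable} if it satisfies three conditions.
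\begin{enumerate}
\item[(S1)] It contains $V$ if and only if it contains all simple constituents of $V$.
\item[(S2)] It is closed under pullback by dominant morphisms.
\item[(S3)] It is closed under $R^dp_!$ for dominant morphisms $p$ of relative dimension $d\leq 1$.
\end{enumerate}

\begin{Lthm}\label{thm:devissage}
Let $\cA$ and $\cB$ be stable classes and let $n\in\{1,2\}$. Suppose that, on varieties of dimension $n$, every unramified member of $\cA$ belongs to $\cB$. Then, on varieties of dimension $n$, every quasi-unipotent member of $\cA$ belongs to $\cB$.
\end{Lthm}

Applied to variations of Hodge structure, this gives a kind of resolution of singularities for Saito's rational Hodge modules.

\begin{Lthm}\label{thm:Hodge}
Let $M$ be a simple polarizable Hodge module on a projective variety $X$, with support of dimension at most two. Then there are a smooth projective variety $Y$, a morphism $f\colon Y\to X$, a polarizable variation of Hodge structure $H$ defined on all of $Y$ and an integer $i$ such that $M$ is a direct summand of the Hodge module $\cH^if_*H$.
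\end{Lthm}

We turn to consequences in arbitrary dimension. A simple local system is \emph{of geometric origin} if, on a dense open subset, it occurs in the cohomology of a smooth projective family. Two well-known conjectures describe these local systems; see \cite{Litt} for a survey.
\begin{enumerate}
\item[(H)] (Simpson \cite[Conjecture 12.4]{Simpson97}) A simple direct summand of the complexification of a polarizable $\Z$-variation of Hodge structure is of geometric origin.
\item[(FM)] (Relative Fontaine--Mazur conjecture, cf.\ \cite{Petrov}) A simple constituent of a lisse $\overline{\Q}_\ell$-sheaf which descends to a model over a finitely generated field is of geometric origin.
\end{enumerate}

\begin{Lthm}\label{thm:motivic}
Each of the conjectures \textup{(H)} and \textup{(FM)} holds on all smooth varieties if it holds on all smooth projective curves. It holds on all smooth curves defined over $\overline{\Q}$, projective or not, if it holds on the projective genus two curve $y^2=x^6-1$.
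\end{Lthm}

The second assertion combines our result with Buonerba's recent proof of the Bogomolov--Tschinkel conjecture \cite{Buonerba}. Finally, we return to the Decomposition Theorem.

\begin{Lthm}\label{thm:Kashiwara}
Let $f\colon X\to Y$ be a morphism of projective varieties of any dimension, and let $P$ be a simple quasi-unipotent perverse sheaf on $X$. Then $Rf_*P$ is a direct sum of shifts of simple perverse sheaves, and the relative Hard Lefschetz theorem holds for $P$.
\end{Lthm}

The statement of Theorem \ref{thm:Kashiwara} is not new. What is new is that we deduce it from Sabbah's theorem by arguments about constructible sheaves alone. It contains the topological Decomposition Theorem for the intersection complexes of all polarizable $\Z$-variations of Hodge structure, and the deduction uses no asymptotic Hodge theory.

Let us briefly recall the history. The Decomposition Theorem is due to Beilinson, Bernstein, Deligne and Gabber \cite{BBD} for sheaves of geometric origin, and to Saito \cite{Saito88,Saito90} for Hodge modules. De Cataldo and Migliorini \cite{DM05} gave a geometric proof for the constant sheaf, which is the model for \cite{WY}. Kashiwara \cite{Kashiwara96} conjectured it for all semisimple holonomic $\mathcal D$-modules. For semisimple perverse sheaves, Mochizuki \cite{Mochizuki} proved the conjecture by analyzing tame harmonic bundles in several variables. There is also an arithmetic proof, due to Drinfeld, B\"ockle--Khare and Gaitsgory \cite{Drinfeld,BK,Gaitsgory}. We know of no earlier description of the perverse sheaves that occur in Sabbah's theorem, even on curves.

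\begin{remark}
We explain what is taken from earlier work and what is left open.
\begin{enumerate}
\item[(I)] Our basic operation is a variant of Katz's middle convolution \cite{Katz}. On the projective line, Katz showed that middle convolution shortens unipotent Jordan blocks (see also \cite{DR}), and the case $n=1$ could be derived from his formulas. Haraoka \cite{Haraoka} studied middle convolution in several variables for hyperplane arrangements. We compute monodromy with parabolic cocycles, as in \cite{DW}.
\item[(II)] On a surface we convolve along the fibres of a Lefschetz pencil. These have positive genus, so we use a kernel of Kodaira--Parshin type \cite{Kodaira,Parshin}. The nodal fibres would then create new unipotent monodromy. We prevent this by twisting with a representation in which no nonseparating curve has a fixed vector. Such representations were constructed by Malestein and Putman \cite{MP} for a different purpose.
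\item[(III)] In the proof of Theorem \ref{thm:Kashiwara}, we pass from local systems to perverse sheaves with the cyclic cover transform of Wen \cite{Wen}, who used it to reprove the theorem for sheaves of geometric origin.
\item[(IV)] We do not know whether Theorem \ref{thm:converse} holds for $n\geq 3$. The proof needs a fibration by curves whose singular points avoid the boundary divisor, and a general linear projection has this property only when $n\leq 2$.
\end{enumerate}
\end{remark}

\subsubsection*{Structure of the paper}
In \S\ref{sec:transform} we construct the transform, show that it can be undone and that it lowers the depth, and prove Theorem \ref{thm:devissage}. In \S\ref{sec:applications} we deduce the other theorems. Appendix \ref{sec:appendix} contains the finite group construction needed for the kernel.

\section{Local systems with unipotent monodromy}\label{sec:transform}

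In this section we prove Theorem \ref{thm:devissage}. We write $j_*$ for the underived direct image under an open embedding. Most of the work takes place in the following situation.

\begin{setup}\label{setup}
Let $X$ be a smooth projective variety of dimension $n\in\{1,2\}$, and let $D$ be a simple normal crossing divisor on $X$. Let $\pi\colon X\to B$ be a surjective morphism, where $B$ is a point if $n=1$ and $B=\bP^1$ if $n=2$. We assume that
\begin{enumerate}
\item[(a)] every fibre of $\pi$ is reduced and irreducible, with at most one singular point, which is a node and does not lie on $D$;
\item[(b)] $D$ is finite over $B$;
\item[(c)] $\pi$ has three pairwise disjoint sections $e_1,e_2,e_3$ that do not meet $D$.
\end{enumerate}
\end{setup}

\subsection{Classical results}

\begin{thm}[\cite{Sabbah}, {\cite[Theorem C]{WY}}]\label{thm:Sabbah}
Let $f\colon Y\to X$ be a morphism of projective varieties with $Y$ smooth, and let $W$ be a semisimple local system on $Y$. Then $Rf_*W$ is a direct sum of shifts of simple perverse sheaves.
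\end{thm}

\begin{lemma}\label{lem:pencil}
Let $X$ be a smooth projective curve or surface, and let $D$ be a simple normal crossing divisor. After blowing up finitely many points outside $D$, we can put $(X,D)$ in Set-up \ref{setup}.
\end{lemma}

\begin{proof}
For curves there is nothing to prove. Embed the surface $X$ so that its degree is at least three and a general hyperplane section $C$ has genus greater than $h^1(X,\mathcal O_X)$. The hyperplanes that are tangent to $X$ at a point of $D$, or contain a component of $D$, form a set of codimension at least two. So a general pencil is a Lefschetz pencil that avoids this set and has no base point on $D$. Blowing up the base points gives $\pi$, and the exceptional curves give the sections.

It remains to see that the nodal fibres are irreducible. The vanishing cycles are conjugate up to sign, and they span the kernel of $H_1(C,\Q)\to H_1(X,\Q)$ \cite[Chapters 2--3]{Voisin}. This kernel is nonzero. Hence no vanishing cycle separates $C$.
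\end{proof}

\subsection{Depth}

Let $X$ be smooth and projective, let $D$ be a simple normal crossing divisor, and let $V$ be a local system on $U=X\setminus D$. The local fundamental group of $U$ at $x\in D$ is abelian. It acts on a nearby fibre of $V$ through operators $T_1,\dots,T_r$, one for each branch of $D$ at $x$.

An arc with limit $x$ has monodromy $\prod T_i^{a_i}$, where the $a_i>0$ are its orders of contact with the branches. Every choice of $x$ and $(a_i)$ is realized by an arc lying in any prescribed dense open subset of $U$. Thus the depth does not change when $U$ is shrunk, and $V$ is quasi-unipotent exactly when all eigenvalues of all the $T_i$ are roots of unity. Clearly the depth does not increase under pullbacks and subquotients.

\begin{definition}
Let $\fn_x$ be the augmentation ideal of the local fundamental group at $x$. We say that $V$ is \emph{$k$-unipotent} along $D$ if $\fn_x^{k+1}$ acts by zero for every $x\in D$.
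\end{definition}

This property passes to subquotients. A $0$-unipotent local system extends to $X$.

\begin{lemma}\label{lem:cover}
Suppose that $V$ has depth at most $k$. Then there is a finite surjective morphism $h\colon X_1\to X$, with $X_1$ smooth and projective, such that $D_1=h^{-1}(D)$ is a simple normal crossing divisor and $h^*V$ is $k$-unipotent along $D_1$.
\end{lemma}

\begin{proof}
Kawamata's covering lemma \cite[Proposition 4.1.12]{Lazarsfeld} gives such an $h$ with prescribed ramification along the components of $D$. We can therefore make the local monodromies $T_i$ of $h^*V$ unipotent. Put $N_i=\log T_i$. The bound on the depth gives $(\sum a_iN_i)^{k+1}=0$ for all positive integers $a_i$. The $N_i$ commute, so all monomials of degree $k+1$ in them vanish. Finally, the $N_i$ and the $T_i-1$ generate the same ideal.
\end{proof}

\subsection{The transform}\label{sec:construction}

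Put $\omega=e^{2\pi i/3}$. We first construct the kernel on a single fibre.

\begin{lemma}\label{lem:kernel}
Let $y,e_1,e_2$ be distinct points of a closed oriented surface $C$. There is a nonzero local system $L$ with finite monodromy on $C\setminus\{y,e_1,e_2\}$ with the following properties.
\begin{enumerate}
\item[(L1)] The local monodromy at $y$ is the scalar $\omega$.
\item[(L2)] There is no nonzero invariant vector along the boundary of a disc that contains exactly one or exactly two of the three points.
\item[(L3)] There is no nonzero invariant vector along a simple closed curve that does not separate $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\omega^3=1$, there is a rank one local system $\kappa$ with monodromy in $\mu_3$ and local monodromy $\omega$ at each of the three points. By Lemma \ref{lem:twogroup}, there is a local system $\alpha$ on $C\setminus\{e_1\}$ whose monodromy group is a finite $2$-group, and which has no invariants along any loop that is nonzero in $H_1(C,\F_2)$. Put $L=\alpha\otimes\kappa$. Then (L1) is clear. If $1$ is an eigenvalue of $L$ along a loop, then it is an eigenvalue of both $\alpha$ and $\kappa$, because their orders are coprime. So (L2) follows from the choice of $\kappa$, and (L3) from the choice of $\alpha$.
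\end{proof}

\begin{construction}\label{con}
We work with Set-up \ref{setup}. Let $B^\circ\subseteq B$ be the open set over which $\pi$ is smooth and $D$ is \'etale, and put
\[ S=\pi^{-1}(B^\circ)\setminus(D\cup e_1\cup e_2\cup e_3). \]
The family of punctured curves
\[ \{(y,x)\in S\times_BX : x\neq y,\ x\notin e_1\cup e_2\}\longrightarrow S \]
is topologically locally trivial, and $e_3$ gives a section. So the fundamental group of its total space is $\Phi\rtimes\pi_1(S)$, where $\Phi$ is that of a fibre. Lemma \ref{lem:kernel} gives a representation $\rho$ of $\Phi$ with finite image $G$. The set $\mathrm{Hom}(\Phi,G)$ is finite, so the stabilizer of $\rho$ in $\pi_1(S)$ has finite index. Let $S'\to S$, $y\mapsto\bar y$, be the corresponding connected finite \'etale cover.

Extending $\rho$ trivially to $\pi_1(S')$, we obtain a local system $L$ with finite monodromy on
\[ \{(y,x)\in S'\times_BX : x\neq\bar y,\ x\notin e_1\cup e_2\}. \]
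It satisfies (L1)--(L3) on every fibre over $S'$, because these properties are preserved by transport in the family. Consider the open subset
\[ Z=\{(y,x)\in S'\times_BS : x\neq\bar y\},\qquad p\colon Z\to S',\quad q\colon Z\to S. \]
It is a finite \'etale cover of the complement of the diagonal in $S\times_BS$. Hence both projections $p$ and $q$ are topologically locally trivial fibrations by smooth curves.

For a local system $V$ on $X\setminus D$, put $M=q^*V\otimes L$. The \emph{transform} of $V$ is the local system
\[ V'=\mathrm{Im}\,(R^1p_!M\to R^1p_*M) \]
on $S'$. Its fibre at $y$ is $H^1(C,j_*M_y)$, where $C$ is the fibre of $\pi$ through $\bar y$ and $M_y$ is the restriction of $M$ to $p^{-1}(y)\subset C$.
\end{construction}

Note that $\dim S'=\dim X$. Our first task is to recover $V$ from $V'$.

\begin{prop}\label{prop:inversion}
If $V$ is simple, then $V|_S$ is a quotient of $R^1q_!(L^\vee\otimes p^*V')$.
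\end{prop}

\begin{proof}
Let $g$ be the genus of $C$. By (L2), $M_y$ has no local invariants at $\bar y$, $e_1$ and $e_2$. So $j_*M_y$ has cohomology only in degree one, and its Euler characteristic gives
\[ \mathrm{rk}\,V'\geq(2g-2+3)\,\mathrm{rk}\,M>0. \]

Put $N=L\otimes p^*V'^{\vee}$. The divisor $\{x=\bar y\}\subset S'\times_BS$ is transverse to the fibres of both projections, and it meets every connected component of each of these fibres. By (L1), the monodromy of $q^*V\otimes N$ around this divisor is the scalar $\omega$. Hence $R^0p_*$ and $R^0q_*$ of $q^*V\otimes N$ both vanish. The two Leray spectral sequences now give
\[ \mathrm{Hom}_{S'}(V',R^1p_*M)\cong H^1(Z,q^*V\otimes N)\cong\mathrm{Hom}_S(V^\vee,R^1q_*N). \]
The left side contains the inclusion of $V'$, which is nonzero. So there is a nonzero map $V^\vee\to R^1q_*N$. By Poincar\'e duality on the fibres of $q$, its dual is a nonzero map $R^1q_!(N^\vee)\to V|_S$. This map is surjective because $V|_S$ is simple.
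\end{proof}

\subsection{Local monodromy of the transform}

The next statement is the heart of the paper.

\begin{prop}\label{prop:depth}
In Construction \ref{con}, suppose that $V$ is $k$-unipotent along $D$, with $k\geq1$. Then $V'$ has depth at most $k-1$.
\end{prop}

\begin{proof}
Fix an arc $t\mapsto y(t)$ in $S'$, and let $T$ be the monodromy of $V'$ along it. We must show that $(T^m-1)^k=0$ for some $m\geq 1$.

\textbf{Step 1: the geometric monodromy.} The map $t\mapsto\bar y(t)\in X$ extends to $t=0$. Let $C_t$ be the fibre of $\pi$ through $\bar y(t)$. Let $\Sigma\subset C_0$ be the finite set consisting of $\bar y(0)$, the points on $D\cup e_1\cup e_2$, and the node if there is one. Choose disjoint small closed balls $O_x\subset X$ around the points $x\in\Sigma$, and then take $t\neq 0$ small. The surface
\[ \Omega_x=C_t\cap O_x \]
is an annulus if $x$ is the node, and a disc otherwise.

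By the \emph{punctures} of $C_t$ we mean $\bar y(t)$ and the points on $D\cup e_1\cup e_2$. They all lie in the interiors of the $\Omega_x$. Since $M$ extends across $e_3$, it defines a local system $M_t$ on the complement of the punctures. Put $\cF=j_*M_t$ and $H=H^1(C_t,\cF)=V'_{y(t)}$.

Outside the balls, the family $C_t$ is topologically trivial over the whole disc, including $t=0$. So $T$ is induced by an orientation-preserving homeomorphism $\varphi$ of $C_t$, together with lifts of $\varphi$ to $V$ and $L$. Here $\varphi$ permutes the punctures and is the identity outside the interiors of the $\Omega_x$. On this outer part, the lifts are the monodromies of $V$ and $L$ in the $t$-direction. There $V$ extends across $t=0$, and $L$ has finite monodromy. After replacing $T$ by a power, we may thus assume that $\varphi$ fixes every puncture and that both lifts are the identity on the outer part.

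\textbf{Step 2: reduction to one point of $\Sigma$.} Let $\varphi_x$ be equal to $\varphi$ on $\Omega_x$ and to the identity elsewhere, and lift it to $M_t$ in the same way. It induces an operator $T_x$ on $H$. These operators commute, and $T=\prod_xT_x$.

A class that restricts to zero on $\Omega_x$ comes from $H^1(C_t,\Omega_x;\cF)$, so it is fixed by $T_x$. On the other hand, for $x'\neq x$, every class in the image of $T_{x'}^m-1$ restricts to zero on $\Omega_x$. Therefore $(T_x^m-1)(T_{x'}^m-1)=0$, and
\[ (T^m-1)^k=\sum_{x\in\Sigma}(T_x^m-1)^k. \]
It suffices to show, for each $x$, that $(T_x^m-1)^k=0$ for all sufficiently divisible $m$.

Call $\Omega_x$ \emph{clean} if $M_t$ has no invariants along any of its boundary circles. In that case $H^*(\partial\Omega_x,\cF)=0$, and the Mayer--Vietoris sequence gives
\begin{equation}\label{eq:split}
H=H^1(\Omega_x,\cF)\oplus H^1(\overline{C_t\setminus\Omega_x},\cF),
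\end{equation}
with $T_x$ acting trivially on the second summand.

\textbf{Step 3: points outside $D$.} Suppose that $x\notin D$. Then $V$ is constant on $O_x$. There are two possibilities.
\begin{itemize}
\item $\Omega_x$ is a disc containing one or two punctures, namely $\bar y(t)$, or one $e_i$, or both. It is clean by (L2).
\item $\Omega_x$ is an annulus containing no puncture except possibly $\bar y(t)$. Its boundary circles do not separate $C_t$, because $C_0$ is irreducible. It is clean by (L3).
\end{itemize}
In both cases, removing the punctures and the boundary from $\Omega_x$ leaves a sphere $\Omega_x^*$ with two or three holes. The homeomorphism $\varphi$ preserves each hole and the orientation, so it is isotopic to the identity on $\Omega_x^*$. Its mapping torus is therefore $\Omega_x^*\times S^1$, and $L$ is a local system with finite monodromy on this product. So $\varphi$ acts on $H^1(\Omega_x^*,L)$ through an automorphism of $L$ of finite order. Since $H^1(\Omega_x,\cF)$ embeds in $V_x\otimes H^1(\Omega_x^*,L)$, it follows from \eqref{eq:split} that $T_x$ has finite order. As $k\geq1$, this is enough.

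\textbf{Step 4: points of $D$.} Suppose that $x\in D$. By (a) and (c) of Set-up \ref{setup}, $\Omega=\Omega_x$ is a disc that does not meet $e_1\cup e_2$. Its punctures are some points $d_1,\dots,d_r$ of $D$, together with $\bar y(t)$ if $\bar y(0)=x$.

Choose a base point on $\partial\Omega$, and let $\Gamma$ be the fundamental group of the punctured curve $C_t$. It is generated by the groups $\Gamma_{\mathrm{in}}$ and $\Gamma_{\mathrm{out}}$ of the parts inside and outside $\Omega$. The group $\Gamma_{\mathrm{in}}$ is free on standard loops $\gamma_1,\dots,\gamma_r$ around the $d_i$, together with a loop $\gamma_0$ around $\bar y(t)$ if $\bar y(0)=x$.

Let $A=V_b\otimes L_b$ be the fibre of $M_t$ at the base point $b$, and put $A_a=\fn_x^aV_b\otimes L_b$. Then $A_{k+1}=0$. The group $\Gamma_{\mathrm{in}}$ acts on $V_b$ through the local fundamental group at $x$. By (L1), it acts on $L_b$ through the character $\chi$ with $\chi(\gamma_0)=\omega$ and $\chi(\gamma_i)=1$ for $i\geq1$. Thus $\Gamma_{\mathrm{in}}$ acts on $A$ by commuting operators, $\gamma_0$ acts as $\omega$, and
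\begin{equation}\label{eq:filtration}
(g-\chi(g))A_a\subseteq A_{a+1}\qquad(g\in\Gamma_{\mathrm{in}}).
\end{equation}

The space $H$ consists of the classes of \emph{parabolic} cocycles $c\colon\Gamma\to A$. This means that $c(gh)=c(g)+gc(h)$, and that $c(\gamma)\in(\gamma-1)A$ for every loop $\gamma$ around a puncture. In particular,
\begin{equation}\label{eq:parabolic}
c(\gamma_i)\in A_1\qquad(i\geq1).
\end{equation}
We say that $c$ has \emph{order at least $a$} if $c(\Gamma_{\mathrm{in}})\subseteq A_a$. This can be tested on generators.

The lift of $\varphi_x$ is the identity at the base point. So, up to replacing it by its inverse, $T_x$ is induced by $\tau c=c\circ\varphi_{x*}$. The automorphism $\varphi_{x*}$ is the identity on $\Gamma_{\mathrm{out}}$, and it sends each $\gamma_i$ to a conjugate $g_i\gamma_ig_i^{-1}$ with $g_i\in\Gamma_{\mathrm{in}}$. Since $g_i$ and $\gamma_i$ commute on $A$, the cocycle rule gives
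\begin{equation}\label{eq:braid}
(\tau c)(\gamma_i)=g_i\,c(\gamma_i)-(\gamma_i-1)\,c(g_i).
\end{equation}

\textbf{Case I}: $\bar y(0)\neq x$. Then $\chi$ is trivial, and every parabolic cocycle has order at least $1$ by \eqref{eq:parabolic}. If $c$ has order at least $a$, then \eqref{eq:filtration} and \eqref{eq:braid} give
\[ (\tau c-c)(\gamma_i)=(g_i-1)c(\gamma_i)-(\gamma_i-1)c(g_i)\in A_{a+1}. \]
Hence $(\tau-1)^kc$ has order at least $k+1$, that is, it vanishes on $\Gamma_{\mathrm{in}}$. It also vanishes on $\Gamma_{\mathrm{out}}$, because $k\geq1$. Therefore $(T_x-1)^k=0$.

\textbf{Case II}: $\bar y(0)=x$. The monodromy along $\partial\Omega$ is $\omega$ times a unipotent operator, so $\Omega$ is clean. By \eqref{eq:split}, we need only consider $H^1(\Omega,\cF)$, which is computed by parabolic cocycles on $\Gamma_{\mathrm{in}}$.

Since $\omega\neq1$, every class has a unique representative $c$ with $c(\gamma_0)=0$. Let $F_a$ be the space of classes for which this representative has order at least $a$. Then $F_1=H^1(\Omega,\cF)$ by \eqref{eq:parabolic}, and $F_{k+1}=0$. Let $c$ represent a class in $F_a$. By \eqref{eq:braid} we have $(\tau c)(\gamma_0)=-(\omega-1)c(g_0)$. So the normalized representative of the class of $\tau c$ is
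\[ c'(g)=(\tau c)(g)+(g-1)c(g_0). \]
For $i\geq1$, we obtain
\[ c'(\gamma_i)=g_i\,c(\gamma_i)-(\gamma_i-1)\bigl(c(g_i)-c(g_0)\bigr)\equiv\chi(g_i)\,c(\gamma_i)\pmod{A_{a+1}}. \]
Thus $T_x$ preserves each $F_a$, and $T_x^3$ is the identity on $F_a/F_{a+1}$. Therefore $(T_x^3-1)^k=0$.
\end{proof}

\subsection{Stable classes}

We make two remarks on the axioms. First, suppose that a class satisfies (S1), (S2) and the case $d=0$ of (S3). Then it is closed under tensor product with any local system $F$ with finite monodromy. Indeed, if the finite \'etale cover $h$ trivializes $F$, then $V\otimes F$ is a direct summand of a sum of copies of $h_*h^*V$.

Second, given (S1), it is enough to check (S3) for simple local systems, and after shrinking the source of $p$. This is because $R^dp_!$ is half exact, and because $R^dp_!(V|_{Z_0})\to R^dp_!V$ is generically surjective for every dense open subset $Z_0$ of the source.

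The following statement is a refinement of Theorem \ref{thm:devissage}, which is the case $\cB_k=\cB$.

\begin{thm}\label{thm:refined}
Let $\cA$ be a stable class and let $n\in\{1,2\}$. Let $\cB_0\subseteq\cB_1\subseteq\cdots$ be classes satisfying \textup{(S1)} and \textup{(S2)}, such that $R^dp_!$ sends $\cB_k$ to $\cB_{k+d}$ for dominant morphisms $p$ of relative dimension $d\leq1$. Suppose that, in dimension $n$, the unramified members of $\cA$ belong to $\cB_0$. Then, in dimension $n$, the members of $\cA$ of depth at most $k$ belong to $\cB_k$.
\end{thm}

\begin{proof}
We use induction on $k$. Let $V\in\cA$ have depth at most $k$. We may assume that it is defined on the complement of a simple normal crossing divisor $D$ in a smooth projective variety $X$. Let $h$ be the cover of Lemma \ref{lem:cover}. Generically, $V$ is a direct summand of $h_*h^*V$. So we may replace $V$ by the simple constituents of $h^*V$, and assume that $V$ is simple and $k$-unipotent along $D$.

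If $k=0$, then $V$ is unramified and we are done. If $k\geq1$, we use Lemma \ref{lem:pencil} to pass to Set-up \ref{setup}. The transform $V'$ is a quotient of $R^1p_!(q^*V\otimes L)$, so it belongs to $\cA$. It lives on a variety of dimension $n$, and it has depth at most $k-1$ by Proposition \ref{prop:depth}. By induction, $V'\in\cB_{k-1}$. Hence $R^1q_!(L^\vee\otimes p^*V')\in\cB_k$, and Proposition \ref{prop:inversion} gives $V\in\cB_k$.
\end{proof}

\section{Applications to the Decomposition Theorem}\label{sec:applications}

\subsection{Outline of the proofs}

\begin{enumerate}
\item[\textbf{Step 1}] Sabbah's theorem shows that the local systems coming from smooth projective varieties form a stable class. Theorem \ref{thm:refined} then gives Theorem \ref{thm:converse}.
\item[\textbf{Step 2}] Taking for $\cA$ a class of Hodge-theoretic or arithmetic local systems gives Theorem \ref{thm:Hodge}, and Theorem \ref{thm:motivic} for curves. A standard spreading argument extends the latter to all dimensions.
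\item[\textbf{Step 3}] Theorem \ref{thm:Kashiwara} reduces to a statement about the monodromy of one-parameter families of punctured lines. Their total spaces are surfaces, so Theorem \ref{thm:converse} applies.
\end{enumerate}

\subsection{Local systems of projective origin}

Let $\cW$ be a class of local systems on smooth projective varieties that is closed under arbitrary pullbacks and under passing to constituents.

\begin{definition}
A generic local system $V$ on $U$ belongs to $\Pro_k(\cW)$ if each of its simple constituents is generically a constituent of some $R^if_*W$. Here $f$ is a morphism from a smooth projective variety $Y$ with $\dim Y\leq\dim U+k$ to a projective model of $U$, and $W\in\cW$ is a local system on $Y$. We put $\Pro(\cW)=\bigcup_k\Pro_k(\cW)$.
\end{definition}

If $\mu\colon Y'\to Y$ is a birational morphism of smooth projective varieties, then $W$ is a direct summand of $R\mu_*\mu^*W$. So we are free to blow up $Y$, and the choice of the model of $U$ does not matter. By the long exact sequence of direct images, we may take $W$ to be simple. Theorem \ref{thm:Sabbah} then shows that the intersection complex of the given constituent of $V$ is, up to shift, a direct summand of $Rf_*W$.

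\begin{lemma}\label{lem:origin}
The classes $\cB_k=\Pro_k(\cW)$ satisfy \textup{(S1)} and \textup{(S2)}, and $R^dp_!$ sends $\cB_k$ to $\cB_{k+d}$ for dominant morphisms $p$ of relative dimension $d\leq 1$. In particular, $\Pro(\cW)$ is stable.
\end{lemma}

\begin{proof}
Condition (S1) holds by definition. For (S2), take the base change of $f$, which is smooth over the generic point, then compactify and resolve. This does not change the relative dimension.

Let $p\colon Z\to U$ be dominant of relative dimension $d\leq1$, and let $V\in\cB_k$ be a simple local system on $Z$. Choose $f$ and a simple $W$ as above. After shrinking $Z$, the complex $V[-i]$ is a direct summand of $(Rf_*W)|_Z$. Put $Y_0=f^{-1}(Z)$. Then $R^dp_!V$ is a direct summand of $R^{i+d}(pf)_!(W|_{Y_0})$.

After blowing up $Y$ outside $Y_0$, we may assume that $pf$ extends to a morphism $g$ from $Y$ to a compactification of $U$, and that $Y\setminus Y_0=\bigcup Y_a$ is a simple normal crossing divisor. The extension by zero of $W|_{Y_0}$ has the resolution
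\[ W\to\bigoplus_aW|_{Y_a}\to\bigoplus_{a<b}W|_{Y_a\cap Y_b}\to\cdots. \]
So every generic constituent of $R^dp_!V$ occurs in some $R^lg_*(W|_{Y'})$, where $Y'$ is either $Y$ or a component of an intersection of the $Y_a$. Each such $Y'$ is smooth and projective, of dimension at most $\dim U+d+k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Write $P=\IC_Z(V)$ with $V$ simple. The case $n=0$ is trivial.

(i) $\Rightarrow$ (ii). Let $\cA$ be the class of all generic local systems, and let $\cW$ be the class of all local systems on smooth projective varieties. Unramified local systems belong to $\Pro_0(\cW)$. By Lemma \ref{lem:origin} and Theorem \ref{thm:refined}, $V\in\Pro_k(\cW)$. As observed before Lemma \ref{lem:origin}, this gives (ii).

(ii) $\Rightarrow$ (i). Generically on $Z$, the local system $V$ occurs in some $(R^if_*W)|_Z$. If $f(Y)\neq Z$, blow up $Y$ so that $f^{-1}(Z)$ is a simple normal crossing divisor. Then $V$ occurs in the direct image from one of its closed strata. In either case we may assume that $f$ maps $Y$ onto $Z$, with relative dimension $d\leq k$, and that $V$ is generically a constituent of $R^if_*W$.

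We now repeat the usual proof of the monodromy theorem \cite[Expos\'e I]{SGA7}. Pull $f$ back along an arc in the open set over which it is smooth, and resolve so that the central fibre $Y_c$ has normal crossings. The local system $W$ is defined on the whole total space, so its nearby cycle complex is $W\otimes R\Psi\C$. The sheaves $R^b\Psi\C$ vanish for $b>d$, and some power $T^m$ of the monodromy acts trivially on them. The spectral sequence
\[ H^a(Y_c,W\otimes R^b\Psi\C)\Rightarrow H^{a+b}(Y_t,W) \]
has at most $d+1$ nonzero rows. Hence $(T^m-1)^{d+1}=0$.
\end{proof}

\subsection{Hodge modules}

Let $\cA_\Q$ be the class of generic local systems whose simple constituents occur in complexifications of quasi-unipotent polarizable $\Q$-variations of Hodge structure. Define $\cA_\Z$ in the same way with $\Z$-variations, which are always quasi-unipotent \cite{Schmid}.

\begin{lemma}\label{lem:Hodgeclass}
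The classes $\cA_\Q$ and $\cA_\Z$ are stable. If a simple member of one of them extends to a smooth projective model $X$, then it occurs in a variation of the same kind defined on all of $X$.
\end{lemma}

\begin{proof}
Conditions (S1) and (S2) are clear. A polarizable variation $H$ has semisimple monodromy \cite{Deligne87}, so a simple constituent $V$ of $H_\C$ is a direct summand. Thus $R^dp_!V$ is a direct summand of $R^dp_!H_\C$. By \cite{Saito90}, $R^dp_!H$ is generically a quasi-unipotent, graded-polarizable variation of mixed Hodge structure. Its graded pieces have invariant lattices if $H$ has one. This proves (S3).

Suppose that $V$ extends to $X$. Let $H_0\subseteq H$ be the isotypic component over $\Q$ whose complexification contains $V$. It is a subvariation \cite{Deligne87}. Its complex constituents are conjugates of $V$ under $\mathrm{Aut}(\C)$, so it has trivial local monodromy on $X$. Hence it extends to $X$ as a variation of Hodge structure \cite{Schmid}.
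\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Hodge}]
We may assume that the support $Z$ of $M$ has positive dimension. Generically on $Z$, the module $M$ is a simple quasi-unipotent variation $M_0$. Let $\cW$ be the class of local systems on smooth projective varieties whose constituents occur in everywhere defined polarizable $\Q$-variations. By Lemma \ref{lem:Hodgeclass}, Theorem \ref{thm:devissage} applies to $\cA_\Q$ and $\Pro(\cW)$.

So there are $f\colon Y\to Z$ and a polarizable variation $H_1$ on $Y$ such that, generically, $M_0$ and some $R^lf_*H_1$ have a common complex constituent. Both local systems are semisimple. Hence the space $E$ of morphisms of local systems from $M_0$ to $R^lf_*H_1$ is nonzero. By the theorem of the fixed part \cite{Schmid}, $E$ is a polarizable Hodge structure. Put $H=H_1\otimes E^\vee$. Evaluation gives a nonzero morphism of variations $M_0\to R^lf_*H$, and this morphism is split injective. Saito's decomposition by strict support \cite{Saito88} extends the splitting to the Hodge modules.
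\end{proof}

\subsection{Geometric origin}

Fix an isomorphism $\overline{\Q}_\ell\cong\C$. Let $\cA_\ell$ be the class of generic local systems whose simple constituents occur in lisse sheaves that descend to a model over a finitely generated field. Its members are quasi-unipotent, by Grothendieck's monodromy theorem \cite[Expos\'e I]{SGA7}.

\begin{lemma}\label{lem:arithmetic}
The class $\cA_\ell$ is stable. If a simple member extends to a smooth projective curve $X$, then it occurs in a lisse sheaf on $X$ that descends to a finitely generated field.
\end{lemma}

\begin{proof}
Suppose that the simple local system $V$ occurs in a sheaf $\cF$ that descends. The socle filtration for the geometric fundamental group is preserved by the arithmetic one. So we may assume that $\cF$ is geometrically semisimple, and then $V$ is a direct summand of it. Stability follows, since pullbacks and the sheaves $R^dp_!\cF$ descend as well. The sum of those geometrically simple subsheaves of $\cF$ that are unramified on $X$ is also preserved by the arithmetic fundamental group. It has trivial inertia, so it extends to a model of $X$.
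\end{proof}

If $\cW$ consists of the constant local systems, then $\Pro(\cW)$ is the class of local systems whose constituents are of geometric origin. It is stable by Lemma \ref{lem:origin}, and it is closed under tensor products and duals. The next lemma is a standard spreading argument, which we include for completeness.

\begin{lemma}\label{lem:spread}
Let $V$ be a local system on a smooth variety $U$. If its pullback to every smooth curve is of geometric origin, then so is $V$.
\end{lemma}

\begin{proof}
We use induction on $\dim U\geq2$, and we may assume that $V$ is simple. After shrinking $U$, a general linear projection gives a topologically locally trivial fibration $\pi\colon U\to B$ by smooth curves $C_b$. By the Lefschetz theorem, each $V|_{C_b}$ is simple. By hypothesis, it is generically a direct summand of the cohomology of a smooth projective family.

The smooth projective families over open subsets of the curves $C_b$ are parametrized by countably many varieties over $B$. Stratify these so that the topology is constant along each connected stratum. Since $\C$ is uncountable, some stratum along which $V|_{C_b}$ occurs must dominate $B$. We obtain a generically finite $B_1\to B$, a dense open subset $U_1\subseteq U\times_BB_1$ and a smooth projective $g\colon Y\to U_1$ such that, for some $i$,
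\[ A=\pi_*\mathcal{H}om(V,R^ig_*\C) \]
is a nonzero local system on $B_1$. After a further generically finite base change, $U_1\to B_1$ has a section $\sigma$.

The evaluation map $V\otimes\pi^*A\to R^ig_*\C$ is injective, because $V$ is simple on the fibres. So $V\otimes\pi^*A$ and $\sigma^*V\otimes A$ are of geometric origin. By induction, so is $\sigma^*V$. Taking tensor products with duals, we find that $A$, and then $V|_{U_1}$, are of geometric origin. We conclude by (S3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:motivic}]
Let $\cA$ be $\cA_\Z$ or $\cA_\ell$, and suppose that the corresponding conjecture holds on smooth projective curves. By Lemmas \ref{lem:Hodgeclass} and \ref{lem:arithmetic}, the unramified members of $\cA$ on curves are of geometric origin. By Theorem \ref{thm:devissage}, so are all members of $\cA$ on curves. The hypotheses of (H) and (FM) are inherited by the constituents of pullbacks to curves. So Lemma \ref{lem:spread} gives the first assertion.

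Now start with a curve over $\overline{\Q}$. In the proof of Theorem \ref{thm:refined}, we can choose the ramified covers and the points $e_i$ over $\overline{\Q}$. All curves that occur are then defined over $\overline{\Q}$, so it suffices to treat a local system $W$ on a smooth projective curve $X$ over $\overline{\Q}$. Let $C_6$ be the curve $y^2=x^6-1$. By \cite[Theorem C]{Buonerba}, there are a connected finite \'etale cover $a\colon C\to C_6$ and a finite surjective morphism $b\colon C\to X$. Then $a_*b^*W$ is a member of $\cA$ on $C_6$, so it is of geometric origin by assumption. Generically, $W$ is a direct summand of $b_*a^*a_*b^*W$.
\end{proof}

\subsection{The Decomposition Theorem in arbitrary dimension}

A constructible complex is called quasi-unipotent if its cohomology sheaves are quasi-unipotent on the strata of a stratification. By Kashiwara \cite{Kashiwara81}, this property is preserved by the six operations and by perverse subquotients. For simple perverse sheaves it agrees with the notion used above.

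\begin{lemma}\label{lem:generic}
Let $B$ be a smooth quasi-projective variety, let $g\colon B\times\bP^1\to B$ be the projection, and let $Q$ be a simple quasi-unipotent perverse sheaf on $B\times\bP^1$. Then the cohomology sheaves of $Rg_*Q$ are generically semisimple local systems.
\end{lemma}

\begin{proof}
If the support of $Q$ is a proper subvariety, then it is finite over the generic point of $B$, and the statement is clear. Otherwise, after shrinking $B$, we may assume that $Q$ is a shift of $j_*V$. Here $V$ is a simple local system on the complement $U$ of a divisor that is finite \'etale over $B$.

We may assume that $\dim B\geq 1$. Choose a smooth curve $C\subseteq B$ such that $\pi_1(C)\to\pi_1(B)$ is surjective. As $U\to B$ is a locally trivial fibration with connected fibres, $\pi_1(U_C)\to\pi_1(U)$ is surjective too. Hence $V|_{U_C}$ is simple. Let $Q_C$ be its intersection complex on the projective surface $\overline C\times\bP^1$. By Theorem \ref{thm:converse}, a shift of $Q_C$ is a direct summand of some $Rh_*W$, with $W$ semisimple on a smooth projective variety. Applying Theorem \ref{thm:Sabbah} to $gh$, we see that the cohomology sheaves of $Rg_*Q_C$ are semisimple on $C$. Up to shift, these are the restrictions to $C$ of the cohomology sheaves of $Rg_*Q$. The latter are therefore semisimple.
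\end{proof}

We recall Wen's transform. Let $Y$ be a projective variety with a very ample line bundle $A$, and put $E=H^0(Y,A^4)\setminus\{0\}$. On $\{(y,s)\in Y\times E: s(y)\neq0\}$, the double cover $z^2=s(y)$ defines a rank one local system $\mathcal L$. Put
\[ \cT(K)=R\mathrm{pr}_{2!}(\mathrm{pr}_1^*K\otimes\mathcal L)[\dim E]. \]

\begin{thm}[{\cite[Theorem A and Proposition 2.3]{Wen}}]\label{thm:Wen}
The functor $\cT$ is perverse $t$-exact and preserves simple perverse sheaves. On the Serre subcategory generated by finitely many perverse sheaves, its restriction to a suitable dense open subset of $E$ is an exact, fully faithful functor to shifted local systems.
\end{thm}

In particular, a perverse sheaf $P$ is semisimple if the generic local system of $\cT(P)$ is semisimple.

The same formula defines a functor $\cT'$ from $Y\times\bP^1$ to $E\times\bP^1$, and $\cT'$ is also $t$-exact and preserves simple objects. Indeed, the proofs of \cite[Propositions 2.2 and 2.3]{Wen} apply unchanged with the extra factor $\bP^1$. They write the functor as a composite of a smooth pullback with connected fibres, a rank one twist, a closed embedding and an incidence transform. The incidence transform is inverted by a fibrewise computation using proper base change, and it is $t$-exact by Artin vanishing.

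\begin{prop}\label{prop:line}
Let $Y$ be projective, let $g\colon Y\times\bP^1\to Y$ be the projection, and let $Q$ be a simple quasi-unipotent perverse sheaf on $Y\times\bP^1$. Then $Rg_*Q$ is a direct sum of shifts of simple quasi-unipotent perverse sheaves.
\end{prop}

\begin{proof}
If $Q=g^*Q_0[1]$, then $Rg_*Q=Q_0[1]\oplus Q_0[-1]$ with $Q_0$ simple. Otherwise $\pH^{\pm1}(Rg_*Q)=0$ by \cite[4.2.6.2]{BBD}, so $Rg_*Q$ is perverse. Let $g'\colon E\times\bP^1\to E$ be the projection. By proper base change and the projection formula,
\[ \cT(Rg_*Q)\cong Rg'_*\cT'(Q). \]
The perverse sheaf $\cT'(Q)$ is simple and quasi-unipotent. By Lemma \ref{lem:generic}, the right side is generically semisimple. By Theorem \ref{thm:Wen}, $Rg_*Q$ is semisimple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Kashiwara}]
Using the graph of $f$, we may assume that $X=Y\times\bP^N$ and that $f$ is the projection. Consider the finite quotient map $c\colon Y\times(\bP^1)^N\to Y\times\bP^N$, and write $P=\IC_Z(V)$. Choose a component $Z_1$ of $c^{-1}(Z)$ that maps onto $Z$, and a simple quotient $V_1$ of the generic local system $c^*V$ on $Z_1$. Generically, $c_*V_1$ is semisimple and contains $V$. So $P$ is a direct summand of $c_*\IC_{Z_1}(V_1)$. The morphism $fc$ is a composite of $N$ projections with fibre $\bP^1$. Applying Proposition \ref{prop:line} $N$ times, we see that $Rf_*P$ is a direct sum of shifts of simple perverse sheaves.

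The relative Hard Lefschetz theorem now follows from the universal hyperplane argument of \cite[5.4.10--5.4.15]{BBD}. Besides the weak Lefschetz theorem, that argument needs only the semisimplicity of the perverse direct images of the pullbacks of $P$ to iterated universal hyperplane sections. These pullbacks are semisimple and quasi-unipotent, so what we have just proved applies to them.
\end{proof}

\appendix

\section{Finite covers without invariant vectors}\label{sec:appendix}

The following lemma is due to Malestein and Putman \cite{MP}. We give a short proof in the form that we need.

\begin{Alemma}\label{lem:twogroup}
Let $F$ be a free group of finite rank. There is a nonzero finite-dimensional complex representation $\alpha$ of $F$, whose image is a finite $2$-group, such that no element with nonzero class in $H_1(F,\F_2)$ has a nonzero fixed vector.
\end{Alemma}

\begin{proof}
Put $H=H_1(F,\F_2)$, and choose a power of two $m\geq\dim H$. Embed $H$ linearly in the field $\F_{2^m}$. The norm to $\F_2$ restricts to a homogeneous polynomial of degree $m$ on $H$, which takes the value $1$ at every nonzero vector. Hence there is a linear form $\lambda$ on $H^{\otimes m}$ such that $\lambda(a^{\otimes m})=1$ for all $a\neq0$.

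Let $R$ be the tensor algebra of $H$ modulo the elements of degree greater than $m$. Then $G=1+R_{>0}$ is a finite $2$-group, and $G_0=1+H^{\otimes m}$ is a central subgroup isomorphic to $H^{\otimes m}$. Define $F\to G$ by sending each free generator $x$ to $1+[x]$. An element $\gamma$ with class $a\in H$ maps to $1+u$, where $u$ has linear part $a$. As $m$ is a power of two, $\gamma^m$ maps to
\[ 1+u^m=1+a^{\otimes m}\in G_0. \]
Let $\alpha$ be the representation of $G$ induced from the character $(-1)^\lambda$ of $G_0$, regarded as a representation of $F$. Since $G_0$ is central, it acts through this character. So $\gamma^m$ acts by $-1$ whenever $a\neq0$.
\end{proof}

In Lemma \ref{lem:kernel} we apply this to $F=\pi_1(C\setminus\{e_1\})$, for which $H_1(F,\F_2)=H_1(C,\F_2)$.

\end{document}
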